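# Invariance of log plurigenera in stable families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the log plurigenera of degree $m\ge2$ are deformation invariant in stable families of semi-log canonical pairs whose coefficients are at least $\frac12$. We also prove that the log pluricanonical sheaves commute with base change, without assuming that the generic fibre is normal. This answers two questions of Kollár. For fixed $m$ we obtain the optimal coefficient bound, $\lfloor m/2\rfloor/m$.

## 1. Introduction

We work with schemes of finite type over $\mathbb C$ and use the terminology of [KM, K13].

Let $S$ be reduced. A flat family $f:(X,\Delta=\sum a_iD_i)\to S$ is *locally stable* if $K_{X/S}+\Delta$ is $\mathbb R$-Cartier and the fibres are semi-log canonical (slc). It is *stable* if moreover $f$ is projective and $K_{X/S}+\Delta$ is $f$-ample. As in [K18a, §13], the effective divisors $D_i$ are part of the data. They are relative Cartier divisors outside a set of codimension at least 2 in every fibre.

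Let $B$ be a sum of some of the $D_i$ with $a_i=1$, possibly $B=0$. Put
$$\Delta^{(m)}=\sum\lfloor ma_i\rfloor D_i,\qquad \mathcal F_m=\omega_{X/S}^{[m]}\bigl(\Delta^{(m)}-B\bigr).$$
We say that $\mathcal F_m$ *commutes with base change* if its pullback by any $S'\to S$ is the corresponding sheaf of the pulled-back family.

### Previous results

Invariance of plurigenera is due to Siu [Siu] for smooth projective families and to Takayama [Tak] for fibres with canonical singularities. For log smooth families see Hacon–McKernan–Xu [HMX] and, in the Kähler case, [LW, HL]. It fails for general families of klt pairs [dFH, Remark 4.10].

For locally stable families, the best results I know are Kollár's.

* If all $a_i\ge\frac12$, then $\mathcal F_m$ is flat and commutes with base change when the generic fibres are normal [K18a, Theorems 1 and 6], or when the fibres are surfaces [K18b, Theorem 1]. The general case is called "the main open question" in [K18a, Question 8].
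* For standard coefficients $\frac12,\frac23,\frac34,\dots,1$, base change holds in all dimensions [K18b].
* For standard coefficients, invariance of the plurigenera of stable families is deduced from vanishing of higher cohomology. See [K18a, Corollary 3] for normal generic fibres and [K18b, Corollary 2] for surfaces. This vanishing can fail for every other coefficient, and Kollár asks after [K18a, Corollary 3] whether invariance holds more generally.

### New results

For $m\ge2$ set
$$\theta_m=\lfloor m/2\rfloor/m\le\tfrac12 .$$

**Theorem A.** *Let $f$ be locally stable over a reduced base. Assume either that $m\in\mathbb Z$ and all $a_i\ge\frac12$, or that $m\ge2$ and all $a_i\ge\theta_m$. Then $\mathcal F_m$ is flat over $S$ and commutes with base change.*

**Theorem B.** *Let $f$ be projective and locally stable over a reduced base. Assume that $f$ is stable, or that the $a_i$ are rational and $K_{X/S}+\Delta$ is $f$-semiample. If $m\ge2$ and all $a_i\ge\theta_m$, then $f_*\mathcal F_m$ is locally free and commutes with base change. In particular,*
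$$s\longmapsto h^0\bigl(X_s,\omega_{X_s}^{[m]}(\Delta_s^{(m)})\bigr)$$
*is locally constant.*

Section 7 shows that $\theta_m$ is optimal for every $m$. It also answers Questions 9 and 10 of [K18a] in the negative.

**Remark on rounding.** Under these hypotheses, suppose a prime divisor $G$ occurs in $D_i$ with multiplicity $k_i$, where $\sum k_i\ge2$. Then $\sum k_i\lfloor ma_i\rfloor\ge2\lfloor m/2\rfloor$. So $\Delta^{(m)}$ and the ordinary round-down can differ along $G$ only if $m$ is odd and $G$ has total coefficient 1, and then they differ by at most 1. In particular $\Delta_s^{(m)}=\lfloor m\Delta_s\rfloor$ if all $a_i>\frac12$, or if $m$ is even, or if the fibre is klt.

Both theorems follow from an extension theorem.

**Theorem C.** *Let $X\to U$ be projective with $U$ affine, let $\tau\in\mathcal O(U)$, and assume that $H=(\tau=0)$ is a Cartier divisor on $X$. Let $m\ge2$. Let $\Delta$ be a $\mathbb Q$-divisor with coefficients in $[\theta_m,1]$ such that $(X,H+\Delta)$ is slc and $K_X+H+\Delta$ is semiample. Then for every reduced divisor $B\le\lfloor\Delta\rfloor$ the residue map*
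$$H^0\bigl(X,\omega_X^{[m]}(mH+\lfloor m\Delta\rfloor-B)\bigr)\to H^0\bigl(H,\omega_H^{[m]}((\lfloor m\Delta\rfloor-B)|_H)\bigr)$$
*is surjective.*

### Method

We use the key idea of Kollár's paper on seminormal log centers [K14]. One lowers part of the boundary and runs a minimal model program (MMP) until a vanishing theorem applies. On the new model the relevant sheaves are Cohen–Macaulay, so what remains is a computation in codimension 2. This is why the bounds do not depend on the dimension.

Kollár used this idea for normal $X$ in [K18a]. He observed there that the models obtained for different components of an slc pair need not glue. We avoid gluing models. We regard pluricanonical forms as continuous functions on a variety with a $\mathbb G_m$-action, and extend such a function over one lc center at a time, with a separate MMP for each center. Seminormality then makes the resulting function regular.

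Working stratum by stratum follows Fujino [F00] and Kollár [K13, Chapters 4–5]. Comparing coefficients along the divisors created by an MMP is in the spirit of [HMX].

## 2. Tools

Through Section 5 we fix $m\ge2$, and all boundaries are rational. A boundary is *admissible* if its nonzero coefficients are at least $\theta_m$. The *strata* of a dlt pair are its irreducible components and its lc centers. Each stratum $V$ carries a dlt pair $(V,\Theta_V)$ by adjunction, whose strata are the strata contained in $V$ [K13, 4.16–4.19].

### 2.1. Results used

**(M1)** [Bir, Theorem 1.1], [HX, Theorem 1.6]. Let $(V,\Theta)$ be $\mathbb Q$-factorial dlt and projective over $T$, with $K_V+\Theta\sim_{\mathbb Q,T}0$. Let $0\le\Theta'\le\Theta$, where $\Theta-\Theta'$ does not dominate the image of $V$. Then some $(K_V+\Theta')$-MMP over $T$ ends with a good minimal model.

**(M2)** [HH, §5 and Theorem 1.7]. Let $V\xrightarrow{g}T\to U$ be projective morphisms of normal quasi-projective varieties. Let $A'\ge0$ be a divisor on $T$ that is ample over $U$, with $(V,\Theta'+g^*A')$ $\mathbb Q$-factorial dlt. If $(V,\Theta')$ has a good minimal model over $T$, then some $(K_V+\Theta'+g^*A')$-MMP over $U$ ends with a good minimal model or a Mori fibre space.

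**(V)** Kollár's torsion-freeness and vanishing theorems; apply [F11, Theorem 6.3] on a log resolution. Let $(V,\Gamma)$ be klt and $\rho:V\to T$ projective and surjective, with $T$ projective over an affine variety. Let $M$ be a $\mathbb Q$-Cartier Weil divisor with $M\sim_{\mathbb Q}K_V+\Gamma+\rho^*(\text{ample})$. Then every $R^i\rho_*\mathcal O_V(M)$ is torsion-free and has no higher cohomology.

**(L)** [K13, Theorem 4.40]. Let $(Y,\Delta_Y)$ be dlt and projective over $Z$, with $K_Y+\Delta_Y\sim_{\mathbb Q,Z}0$. Suppose the fibre over $z$ is connected. Then the strata that are minimal among those meeting this fibre all have the same image in $Z$.

**(D)** [K13, Theorem 7.20]. Let $(X,\Delta)$ be slc and $M$ a $\mathbb Q$-Cartier Weil divisor that is Cartier in codimension 1. If $x$ is not the generic point of an lc center, then $\operatorname{depth}_x\mathcal O_X(M)\ge\min(3,\operatorname{codim}x)$.

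### 2.2. The computation in codimension 2

**Lemma 1.** *Let $(V,\Theta')$ be dlt, $\Sigma$ a component of $\lfloor\Theta'\rfloor$, and $E\subset\Sigma$ a prime divisor that is not an lc center. Let $D_j$ be the other components of $\Theta'$ containing $E$. Take any numbers $a_j\ge\theta_m$, and let $b$ be the coefficient of $E$ in $\operatorname{Diff}_\Sigma(\sum a_jD_j)$.*

1. *Either $b=0$ or $b\ge\theta_m$.*
2. *Let $\sigma$ be a rational $m$-canonical form on $\Sigma$ whose pole order $e$ along $E$ satisfies $e\le mb$ and $e<m$. At the generic point of $E$, $\sigma$ is the residue of a section of $\mathcal O_V\bigl(m(K_V+\Sigma)+\sum\lfloor ma_j\rfloor D_j\bigr)$.*
3. *If $b<1$ and $mb\in\mathbb Z$, then $ma_j\in\mathbb Z$ for all $j$.*

We do not assume that $(V,\Sigma+\sum a_jD_j)$ is lc.

*Proof.* At the generic point of $E$, the pair $(V,\Sigma)$ is étale locally a quotient of a regular pair $(V',\Sigma')$ by a group $\mu_n$ acting freely in codimension 1. The map $\Sigma'\to\Sigma$ has ramification index $n$ along $E$ [K13, 3.32, 3.45]. Let $k_j\ge1$ be the intersection multiplicity of $\Sigma'$ with the pullback of $D_j$. Then
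$$b=1-\frac1n+\frac1n\sum k_ja_j,$$
which gives (1).

On $V'$ the sheaf in (2) is invertible, and taking invariants is exact. Hence $\sigma$ is a residue if and only if
$$ne-m(n-1)\le\sum k_j\lfloor ma_j\rfloor.\tag{2.1}$$
The hypothesis $e\le mb$ says that the integer on the left is at most $\sum k_jma_j$. This gives (2.1) when $\sum k_j\le1$. When $\sum k_j\ge2$, the right side is at least $2\lfloor m/2\rfloor\ge m-1$. The left side is at most $m-n$, because $e\le m-1$. This proves (2).

For (3), apply (2.1) with $e=mb$. ∎

By (1), admissibility passes to strata. It is also preserved by normalization, dlt modifications and birational contractions.

### 2.3. Continuous functions

Let $Q$ be reduced. Call a function $Q(\mathbb C)\to\mathbb C$ *c-regular* if its pullback to the normalization $Q^n$ is regular. These are the regular functions on the seminormalization. In particular, they are regular wherever $Q$ is normal or has double normal crossings.

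For a finite surjection of normal varieties, the normalized trace of a regular function is regular. Its value at a point is a weighted average of the values on the fibre. Together with Stein factorization, this gives the following standard facts.

* Pullbacks of c-regular functions are c-regular.
* If $q$ is proper and surjective and $\phi\circ q$ is c-regular, then so is $\phi$.

Hence c-regular functions glue on finite closed covers. They also descend along proper surjections with connected fibres.

### 2.4. Forms as functions

For an slc pair $(X,\Delta)$ put
$$\mathcal M_j=\omega_X^{[jm]}(\lfloor jm\Delta\rfloor),\qquad \widetilde X=\operatorname{Spec}_X\bigoplus_{j\in\mathbb Z}\mathcal M_j .$$
This is a reduced scheme with a $\mathbb G_m$-action, and it is normal over the normal locus of $X$. Sections of $\mathcal M_j$ are the regular functions of weight $j$. Where $m\Delta$ is integral and $\mathcal M_1$ is invertible, $\widetilde X\to X$ is a $\mathbb G_m$-bundle.

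Now assume that we are given

$(*)$ a projective morphism $h:X\to Z$ to a quasi-projective scheme with $h_*\mathcal O_X=\mathcal O_Z$, and $r>0$ such that $rm\Delta$ is integral and $\mathcal M_r\cong h^*\mathcal A$ for a line bundle $\mathcal A$.

Set
$$P=\operatorname{Spec}_Z\bigoplus_{j\in\mathbb Z}h_*\mathcal M_j.$$
Then $P/\mu_r$ is the $\mathbb G_m$-bundle of $\mathcal A$, so every fibre of $P\to Z$ is a single orbit. The map $\widetilde X\to P$ is the Stein factorization of the proper map $\widetilde X\to P/\mu_r$. It is therefore proper and surjective with connected fibres.

For a closed set $W\subset Z$, write $P_W$ for its reduced preimage in $P$. We use the same notation for $\widetilde X\to X$. If $W$ is irreducible, then so is $P_W$. Indeed, $\mu_r$ permutes its components transitively, while the connected group $\mathbb G_m$ preserves each of them.

Let $\mu_{d(z)}$ be the stabilizer of the orbit over $z$. Then $d(z)$ is the least positive weight of a unit on $P$ over a neighbourhood of $z$. So the set $\{d=1\}$ is open. A function of weight one vanishes over its complement. A unit of weight one forces $m\Delta$ to be integral.

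A *model* is a $\mathbb Q$-factorial dlt pair $(Y,\Delta_Y)$, possibly disconnected, that is projective over $Z$ and crepant birational over $Z$ to the normalization of $(X,\Delta)$. We also write $h$ for $Y\to Z$.

On a normal pair, a rational form is a section of $\mathcal M_j$ if and only if its $r$-th power is a section of $\mathcal M_{jr}$. So for each stratum $V$ of a model, iterated Poincaré residues, taken in a fixed order, define an equivariant morphism
$$\widetilde V\to P .$$
Modulo $\mu_r$ it is the pullback of a $\mathbb G_m$-bundle along $V\to Z$. Hence it is proper, with image $P_{h(V)}$.

## 3. Centers

Assume $(*)$. A *center* is the image in $Z$ of a stratum of a model. The set of centers is finite and independent of the model.

**Lemma 2.** *Let $z\in Z$ be a closed point.*

1. *There is a unique smallest center $W_z$ containing $z$, and it is unibranch at $z$.*
2. *Let $V$ be a stratum of a model. If some connected component of the fibre of $V$ over $z$ is disjoint from $\lfloor\Theta_V\rfloor$, then $h(V)=W_z$.*

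*Proof.* Choose an étale neighbourhood $(Z',z')\to(Z,z)$ such that every stratum of $Y'=Y\times_ZZ'$ has nonempty connected fibre over $z'$. Such neighbourhoods are cofinal, since the finite parts of the Stein factorizations split over the henselization. Arrange the same for a dlt modification of the normalization of $X$.

By (L), all minimal strata of a component $Y'_i$ have the same image $W'_i$. This is the smallest image of any stratum of $Y'_i$, so it is a crepant birational invariant.

We claim that all $W'_i$ coincide. For this we may use the dlt modification. The scheme $X'=X\times_ZZ'$ is connected and $S_2$, hence connected in codimension 1 by Hartshorne's theorem. Suppose two components $X'_1,X'_2$ meet in a divisor. It gives divisorial strata in $Y'_1$ and $Y'_2$. These are crepant birational over $Z'$, because the gluing involution preserves the different. Each of them contains a minimal stratum, so $W'_1=W'_2$. This proves the claim. Call the common image $W'$.

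Let $W_z$ be the closure of the image of $W'$ in $Z$. It is a center, and it lies in every center through $z$. Each component of its preimage in $Z'$ is the image of a stratum. Such a component contains $W'$, and so equals $W'$ by dimension. Since the neighbourhoods are cofinal, $W_z$ is unibranch at $z$.

In (2), the component of $V\times_ZZ'$ containing the given part of the fibre is a minimal stratum. Its image is therefore $W'$. ∎

The next lemma replaces the gluing of birational models.

**Lemma 3.** *Assume that $\Delta$ is admissible. Let $W=W_z$, let $\nu:P_W^n\to P_W$ be the normalization, and let $\psi$ be a regular function of weight one on $P^n_W$. Then $\psi$ is constant on every fibre of $\nu$ over $z$.*

*Proof.* Since $W$ is unibranch at $z$, the preimage of $z$ in $P_W^n$ is a single orbit. The lemma is clear if $\psi$ vanishes on it. It is also clear if $d(z)=1$, because an equivariant map from an orbit to a free orbit is bijective. So we assume that $\psi$ is nonzero over $z$, and prove that $d(z)=1$.

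Shrink $Z$ so that $\psi$ is a unit and every center contains $z$, hence $W$. The generic stabilizer of $P_W$ is trivial, so $W$ meets $\{d=1\}$.

*Step 1: $m\Delta$ is integral over a neighbourhood of $z$.*

Let $Y$ be a $\mathbb Q$-factorial dlt modification of the normalization, and put $F=\{m\Delta_Y\}$. The set $h(F)$ is disjoint from $\{d=1\}$, so it contains no center. Suppose that $z\in h(F)$.

By (M1), we can run a $(K_Y+\Delta_Y-F/m)$-MMP over $Z$ on each component. We obtain $Y^+$, on which $-F^+$ is nef over $Z$. The map $Y\dashrightarrow Y^+$ is crepant for $K_Y+\Delta_Y$ and is an isomorphism over $Z\setminus h(F)$. Every lc center of $(Y^+,\Delta_Y^+)$ has its generic point over this open set. So this pair is dlt, and it is an admissible model.

On a common resolution, the pullback of $F^+$ is at least the pullback of $F$. Thus $F^+$ still meets the fibre over $z$. Since $-F^+$ is nef, $\operatorname{Supp}F^+$ contains a connected component $\Gamma$ of that fibre.

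Let $V$ be minimal among the strata of $Y^+$ that meet $\Gamma$. By Lemma 2(2), $h(V)=W$. So $\widetilde V\to P_W$ factors through $P_W^n$, and $\psi$ gives a unit of weight one on $\widetilde V$. Hence $m\Theta_V$ is integral.

Choose a chain of strata $V_0\supset V_1\supset\dots\supset V_c=V$, where $V_0$ is a component of $Y^+$ and each stratum is a divisor in the previous one. Each $V_i$ meets $F^+$ and is not contained in it. So $F^+|_{V_i}$ is a nonzero effective $\mathbb Q$-Cartier divisor.

We claim that all its components have non-integral coefficient in $m\Theta_{V_i}$. For $i=0$ this is the definition of $F^+$. A component of $F^+|_{V_{i+1}}$ lies in a component of $F^+|_{V_i}$. It is not an lc center, since it lies over $h(F)$. So Lemma 1(3) gives the inductive step. For $i=c$ the claim contradicts the integrality of $m\Theta_V$.

*Step 2: $d:=d(z)$ equals 1.*

Shrink $Z$ so that $m\Delta$ is integral and $P$ carries a unit $u$ of weight $d$. Put
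$$X'=(u=1)\subset\widetilde X,\qquad Z'=(u=1)\subset P .$$
Then $X'=\operatorname{Spec}_X\bigoplus_{j=0}^{d-1}\mathcal M_j$ is $S_2$ and is étale over $X$ in codimension 1. With the pulled-back boundary it is slc, and $X'\to Z'$ satisfies $(*)$. We have $Z=Z'/\mu_d$, and there is a single point $z'$ over $z$.

By the ramification formula for discrepancies [KM, 5.20], the centers of $Z$ are exactly the images of the centers of $Z'$. So all centers of $Z'$ have dimension at least $\dim W$, and one of them, $W'$, maps onto $W$. It must be the smallest center through $z'$. By Lemma 2(1), $W'$ is $\mu_d$-invariant and unibranch at $z'$. Therefore $\mu_d$ fixes the unique point of $(W')^n$ over $z'$.

The surjection $\mathbb G_m\times(W')^n\to P_W$ lifts uniquely to $P_W^n$. This gives a $\mu_d$-equivariant map $(W')^n\to P_W^n$. So $P_W^n$ has a $\mu_d$-fixed point. As $\psi$ is a unit of weight one, $d=1$. ∎

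## 4. Extension from the boundary of a dlt pair

**Proposition 4.** *Let $V\xrightarrow{g}T\to U$ be projective morphisms, with $U$ affine and $g$ a contraction of normal varieties. Let $(V,\Theta)$ be an admissible $\mathbb Q$-factorial dlt pair with $K_V+\Theta\sim_{\mathbb Q}g^*A$, where $A$ is ample. Put*
$$\Sigma=\lfloor\Theta\rfloor,\qquad F=\{m\Theta\},\qquad L=mK_V+\lfloor m\Theta\rfloor .$$
*Let $\phi$ be a c-regular function of weight one on $\widetilde V_\Sigma$. Assume that:*

1. *neither $\Sigma$ nor $F$ dominates $T$;*
2. *for some $\tau\in\mathcal O(U)$, the zero set of $\tau$ on $V$ lies in $\Sigma$, and $\phi$ is not identically zero over this set.*

*Then $\phi$ is the restriction of a section of $\mathcal O_V(L)$.*

Condition (2) cannot be dropped. For $m=3$ and $(\mathbb P^1,[\infty]+\frac35[0]+\frac35[1])$ we have $\deg L=-1$.

*Proof.* On each component $\Sigma_j$ of $\Sigma$, the function $\phi$ defines a rational $m$-canonical form $\sigma_j$. Since $\Sigma_j$ is normal, $\sigma_j^r$ is a regular section of $rm(K_{\Sigma_j}+\Theta_{\Sigma_j})$ for divisible $r$. Call an lc center of $(V,\Theta)$ *active* if $\phi$ is not identically zero over it.

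Put $\Theta_t=\Theta-tF/m$, so that
$$K_V+\Theta_t=(1-t)(K_V+\Theta)+\tfrac tmL.\tag{4.1}$$
Fix a rational $t\in(0,1)$. By (M1), $(V,\Theta_1)$ has a good minimal model over $T$. Apply (M2) with a general $A'\sim_{\mathbb Q}\frac{1-t}tA$, after replacing $U$ by $\operatorname{Spec}H^0(V,\mathcal O_V)$. We get a $(K_V+\Theta_t)$-MMP over $U$,
$$V=V^0\dashrightarrow V^1\dashrightarrow\dots\dashrightarrow V^+,$$
ending with a good minimal model or a Mori fibre space. Superscripts denote birational transforms. The pairs $(V^i,\Theta^i_t)$ are dlt, although the pairs $(V^i,\Theta^i)$ need not be lc.

Let $p,q$ be the maps from a common resolution to $V$ and $V^i$. The negativity lemma gives
$$\begin{aligned}G_t&:=p^*(K_V+\Theta_t)-q^*(K_{V^i}+\Theta^i_t)\ge0,\\ G_0&:=q^*(K_{V^i}+\Theta^i)-p^*(K_V+\Theta)\ge0 .\end{aligned}\tag{4.2}$$
The second inequality holds because $K_V+\Theta$ is nef. Both divisors are $q$-exceptional, and $G_t$ contains every divisor contracted by $V\dashrightarrow V^i$.

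Put $\mathcal Q^i=\mathcal O(L^i)/\mathcal O(L^i-\Sigma^i)$. We prove the following by induction on $i$.

* $(\mathrm a_i)$ The map $V\dashrightarrow V^i$ is an isomorphism at the generic point of every active lc center.
* $(\mathrm b_i)$ The forms $\sigma_j$ on the components of $\Sigma^i$ come from a global section $\sigma$ of $\mathcal Q^i$.

Statement $(\mathrm a_0)$ is trivial.

*Step 1: $(\mathrm a_i)$ implies $(\mathrm b_i)$.*

The sheaves $\mathcal O(L^i)$ and $\mathcal O(L^i-\Sigma^i)$ are Cohen–Macaulay [KM, 5.25]. Hence $\mathcal Q^i$ is a Cohen–Macaulay sheaf on $\Sigma^i$. So it suffices to check regularity at the generic point of each prime divisor $E\subset\Sigma^i$.

Suppose $E$ is an lc center of $(V^i,\Theta_t^i)$. Then the MMP is an isomorphism near its generic point [KM, 3.38]. There $\Sigma$ has double normal crossings and $\widetilde V$ is a $\mathbb G_m$-bundle. So $\phi$ is regular there.

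Otherwise $E$ lies on a single component $\Sigma^i_j$, and we may assume $\sigma_j\ne0$. Let $e$ be the pole order of $\sigma_j$ along $E$. Put $\beta=-a(E,\Sigma_j,\Theta_{\Sigma_j})$. Let $b$ be the coefficient of $E$ in $\operatorname{Diff}_{\Sigma^i_j}(\Theta^i-\Sigma^i_j)$. Then
$$e\le m\beta,\qquad\beta\le1,\qquad\beta\le b .$$
The first inequality holds because $\sigma_j^r$ is regular. The second holds because $(\Sigma_j,\Theta_{\Sigma_j})$ is lc. The third follows by restricting $G_0\ge0$ to the birational transform of $\Sigma_j$.

If $e=m$, then $\beta=1$ and $\sigma^r_j$ does not vanish identically on the center of $E$ on $\Sigma_j$. That center is then an active lc center. By $(\mathrm a_i)$, $E$ is its birational transform. Since $\Theta_t=\Theta$ near the generic point of any lc center, $E$ is an lc center of $(V^i,\Theta^i_t)$, a contradiction.

So $e<m$, and Lemma 1(2) applies.

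*Step 2: the next extremal contraction $\pi:V^i\to R$, if there is one, is birational, and $(\mathrm a_{i+1})$ holds.*

Let $x\in V^i$ be a general point of an active lc center. Near $x$ the variety is smooth and $\Theta^i=\Theta^i_t=\Sigma^i$.

Let $C\subset\Sigma^i$ be a complete curve through $x$. A power of $\sigma$ is a section of a Cartier multiple of $L^i|_{\Sigma^i}$ that is nonzero at $x$. So $L^i\cdot C\ge0$. The transform of a general effective divisor $\mathbb Q$-linearly equivalent to $g^*A$ misses $x$. So $(K_{V^i}+\Theta^i)\cdot C\ge0$. By (4.1), $\pi$ does not contract $C$. Therefore
$$x\text{ is an isolated point of }\Sigma^i\cap\pi^{-1}(\pi(x)).\tag{4.3}$$

By hypothesis (2), some component of the divisor of $\tau$ is active. The zero set of $\tau$ on $V^i$ lies in $\Sigma^i$ and is a union of fibres of $\pi$. Taking $x$ on this component, we see from (4.3) that $\pi$ is birational.

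Return to an arbitrary active center, and work over an affine neighbourhood of $\pi(x)$. By (4.3) and Zariski's main theorem, every coherent sheaf on $\Sigma^i$ is generated at $x$ by its global sections. Apply this to $\mathcal O(K_{V^i}+\Sigma^i)/\mathcal O(K_{V^i})$. Since $V^i$ has rational singularities, $R^1\pi_*\mathcal O(K_{V^i})=0$ by Grauert–Riemenschneider vanishing. So $\mathcal O(K_{V^i}+\Sigma^i)$ has a section that is nonzero at $x$.

The divisor $\Theta^i_t-\Sigma^i$ is effective and misses $x$. Hence any curve through $x$ contracted by $\pi$ would have nonnegative degree against $K_{V^i}+\Theta_t^i$. There is thus no such curve, and $\pi$ is an isomorphism near $x$. This proves $(\mathrm a_{i+1})$.

*Step 3: lifting $\sigma$.*

By Step 2, the MMP ends with a good minimal model for every rational $t\in(0,1)$. In particular, every such $K_V+\Theta_t$ is $\mathbb Q$-linearly equivalent to an effective divisor.

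By admissibility, $\Theta_1$ and $\Theta$ have the same support. Choose $t$ so close to 1 that $\Theta_\lambda\ge0$, where $\lambda=m-(m-1)t>1$. On $V^+$ we have
$$L^+-\Sigma^+=K_{V^+}+(\Theta^+_\lambda-\Sigma^+)+N,\qquad N=(m-1)(K_{V^+}+\Theta_t^+).$$
The pair $(V^+,\Theta^+_\lambda-\Sigma^+)$ is klt and $N$ is semiample. Let $\rho:V^+\to T^+$ be the contraction defined by $N$.

For rational $t'\in(t,1)$ we have
$$K_V+\Theta_t\sim_{\mathbb Q}\tfrac t{t'}(K_V+\Theta_{t'})+\bigl(1-\tfrac t{t'}\bigr)g^*A .$$
Since $g(\Sigma)\ne T$, it follows that $N$ is $\mathbb Q$-linearly equivalent to an effective divisor whose support contains $\Sigma^+$. Hence $\Sigma^+$ does not dominate $T^+$, and $\rho_*\mathcal Q^+$ is a torsion sheaf.

By (V), the map $\rho_*\mathcal Q^+\to R^1\rho_*\mathcal O(L^+-\Sigma^+)$ is zero, and $H^1(T^+,\rho_*\mathcal O(L^+-\Sigma^+))=0$. So $\sigma$ lifts to a section $s\in H^0(V^+,L^+)$.

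Finally, (4.1) and (4.2) give
$$\tfrac tm(p^*L-q^*L^+)=G_t+(1-t)G_0 .$$
So $s$ is also a section of $\mathcal O_V(L)$, and it vanishes along every contracted divisor. If $\Sigma_j$ is contracted, then it is not active, so $\sigma_j=0$. Thus $s$ has residue $\sigma_j$ on every $\Sigma_j$. The c-regular functions $s$ and $\phi$ agree on a dense open subset of $\widetilde V_\Sigma$, hence everywhere. ∎

## 5. Proof of Theorem C

Apply §2.4 to the pair $(X,H+\Delta)$, with $h:X\to Z$ the contraction over $U$ defined by $K_X+H+\Delta$. Then $\mathcal A$ is ample. The set $Z_0=(\tau=0)=h(H)$ is a union of centers, and $H=h^{-1}(Z_0)$.

No lc center of $(X,\Delta)$ lies in $H$, so $H$ is $S_2$ by (D). At its codimension 1 points $H$ is smooth or nodal, and $\Delta$ avoids these nodes. So $\mathcal M_1$ and $\mathcal M_1(-B)$ are invertible there. The sheaf on $H$ in Theorem C is the $S_2$-hull of $\mathcal M_1(-B)|_H$. Let $s_0$ be a global section of it.

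*Step 1: $s_0$ defines a c-regular function on $P_{Z_0}$.*

The power $s_0^r$ is a section of $\mathcal M_r|_H$. It vanishes on $H\cap\operatorname{Supp}(\{m\Delta\}+B)$, which has pure codimension 1 in $H$.

Let $x\in H$ be a point where $s_0^r\ne0$. Near $x$, the divisor $m\Delta$ is integral and $B=0$. By (D), $\mathcal M_1|_H$ is $S_2$ near $x$, so it is generated there by $s_0$. By Nakayama's lemma, $\mathcal M_1$ is invertible at $x$.

Thus $s_0$ is a regular function of weight one on $\widetilde X_H$ over the open set $\{s^r_0\ne0\}$. Extend it by zero. The extension has regular $r$-th power and is regular where it is nonzero, so it is c-regular. The map $\widetilde X_H\to P_{Z_0}$ is proper and surjective with connected fibres. Hence the extension descends to a c-regular function $\phi$ of weight one on $P_{Z_0}$.

*Step 2: extension by zero.*

Let $Z_1$ be the union of $Z_0$ and all centers $W$ such that $\phi$ vanishes identically over $W\cap Z_0$. Extend $\phi$ to $P_{Z_1}$ by zero over these centers. They include the images of the components of $B$, because $s_0^r$ vanishes on $B\cap H$.

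*Step 3: adding one center.*

Suppose $\phi$ has been extended to a c-regular function of weight one on $P_{Z'}$, where $Z'\supset Z_1$ is a union of centers and $Z'\ne Z$. Choose a center $W\not\subset Z'$ of minimal dimension. By Lemma 2(1),
$$W\cap Z'=\{z\in W: W_z\ne W\}.\tag{5.1}$$

Let $Y$ be a $\mathbb Q$-factorial dlt modification of the normalization of $(X,H+\Delta)$. Let $(V,\Theta)$ be minimal among its strata that map onto $W$. Let $V\xrightarrow gT\to W$ be the Stein factorization, and put $\Sigma=\lfloor\Theta\rfloor$. The components of $\Sigma$ map onto smaller centers. Together with Lemma 2(2) and (5.1), this shows that
$$g(\Sigma)\text{ is the full preimage of }W\cap Z'\text{ in }T.\tag{5.2}$$

So $\phi$ pulls back to $\widetilde V_\Sigma$. We check the hypotheses of Proposition 4.

Since $W\not\subset Z_1$, the function $\phi$ is nonzero over some $z\in W\cap Z_0$. Then $d(z)=1$, so $m\Theta$ is integral over a neighbourhood of $z$. With (5.2) this gives hypothesis (1).

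The zero set of $\tau$ on $Y$ is a union of components of $\lfloor\Delta_Y\rfloor$, and it does not contain $V$. So its intersection with $V$ lies in $\Sigma$. This intersection maps onto $W\cap Z_0$, which contains $z$. This gives hypothesis (2).

All these properties persist on a small $\mathbb Q$-factorial dlt modification of $V$, so we may assume that $V$ is $\mathbb Q$-factorial. Proposition 4 now gives a regular function $s$ of weight one on $\widetilde V$ that agrees with $\phi$ on $\widetilde V_\Sigma$.

Let $P'\to T$ be the space of §2.4 for $(V,\Theta)\to T$. It is normal and finite over $P_W^n$, and $s$ is a regular function on it. The fibres of $P'\to T$ are orbits. So by (5.2), $\widetilde V_\Sigma$ maps onto the full preimage of $P_{W\cap Z'}$ in $P'$. On this preimage, $s$ equals the pullback of $\phi$.

Let $\psi$ be the normalized trace of $s$ to $P^n_W$. It has weight one, and $\psi=\phi\circ\nu$ over $W\cap Z'$. By (5.1) and Lemma 3, $\psi$ is also constant on the remaining fibres of $\nu$. So $\psi$ descends to a c-regular function on $P_W$. Gluing it to $\phi$ extends $\phi$ to $P_{Z'\cup W}$.

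*Step 4: conclusion.*

After finitely many steps, $\phi$ is defined on all of $P$. Pull it back to $\widetilde X$. Over the complement of a codimension 2 subset of $X$, the scheme $\widetilde X$ is normal or has double normal crossings. There $\phi$ is regular, so it is a section of $\mathcal M_1$. It extends to $X$ because $\mathcal M_1$ is $S_2$.

By Step 2 this section vanishes along $B$. Its residue agrees with $s_0$ at the generic points of $H$, and hence equals $s_0$. ∎

## 6. Proofs of Theorems A and B

We first record two variants of Theorem C.

(i) If $K_X+H+\Delta$ is ample over $U$, for instance if $X=U$, then $\Delta$ may have real coefficients. Indeed, the slc boundaries with support in a given divisor form a rational polytope. Replace $\Delta$ by a nearby rational point of the smallest rational affine space containing it. This fixes the rational coefficients. It preserves the slc property, ampleness, $\lfloor m\Delta\rfloor$ and the rational lower bound on the coefficients.

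(ii) If $X=U$ and the coefficients are at least $\frac12$, then any $m\in\mathbb Z$ is allowed. Make $\Delta$ rational as in (i), and add a large divisible integer to $m$. This only twists both sheaves by a line bundle.

*Proof of Theorem A.* First let $S$ be smooth. The statement is local, so assume that $X$ is affine. Choose coordinates $t_1,\dots,t_k$ at $s\in S$. Put $X_i=(t_1=\dots=t_i=0)$, with boundary $\Delta_i$. Let $\mathcal F_{m,i}$ be the sheaf attached to the family $X_i$.

After shrinking $S$, each pair $(X_i,X_{i+1}+\Delta_i)$ is slc by inversion of adjunction [K23, Theorem 4.54]. By the remark on rounding, $\mathcal F_{m,i}$ has the form $\omega^{[m]}_{X_i}(\lfloor m\Delta_i\rfloor-B_i)$ for a reduced divisor $B_i\le\lfloor\Delta_i\rfloor$.

By Theorem C with $U=X_i$, the map
$$\mathcal F_{m,i}/t_{i+1}\mathcal F_{m,i}\to\mathcal F_{m,i+1}$$
is surjective. It is injective because it is generically an isomorphism and its source is $S_1$. So $t_1,\dots,t_k$ is a regular sequence on $\mathcal F_m$, with $S_2$ quotient. Hence $\mathcal F_m$ is flat with $S_2$ fibres. Such a sheaf commutes with every base change [HK, §3].

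For reduced $S$, by [K18a, Proposition 16] it suffices to prove the assertion for the families obtained by pullback to spectra of discrete valuation rings. Any map from such a spectrum to $S$ factors through a resolution of the closure of its image. So the smooth case applies. ∎

*Proof of Theorem B.* By Theorem A and Grauert's theorem, it suffices to show that $h^0(X_s,\mathcal F_m|_{X_s})$ is locally constant. We may therefore assume that $S$ is a smooth affine curve and $s=(\tau=0)$. Theorem C gives
$$H^0(X,\mathcal F_m)/\tau H^0(X,\mathcal F_m)\cong H^0(X_s,\mathcal F_m|_{X_s}).$$
Since $f_*\mathcal F_m$ is torsion-free, the left side has dimension $\operatorname{rank}f_*\mathcal F_m$. ∎

## 7. Examples

**Example 1: the bound for plurigenera is optimal.** Let two points of weight $a=\theta_m-\varepsilon$ collide on a fixed curve of genus 2, where $0<\varepsilon<\frac1{2m}$. The fibres are stable and klt. We have $\lfloor2ma\rfloor=2\lfloor ma\rfloor+1$, so $h^0(mK_{X_s}+\lfloor m\Delta_s\rfloor)$ jumps.

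For the next examples, let $Y$ be the total space of $\mathcal O(-\alpha)\oplus\mathcal O(-\beta)$ over $\mathbb P^N$. Use homogeneous coordinates $u_0,\dots,u_N,x,y$ of degrees $1,\dots,1,-\alpha,-\beta$. Let $Y\to X$ be the small contraction of the zero section $E$. Then $\operatorname{Cl}X=\operatorname{Pic}Y=\mathbb Z$ and $\deg K_Y=\alpha+\beta-N-1$. A boundary with $\deg(K_Y+\Delta)=0$ descends crepantly to $X$.

**Example 2: the bound in Theorems A and C is optimal.** Take $N=\alpha=1$ and $\beta>m$. Put
$$D_\pm=(y=\pm x^\beta),\qquad H=(xu_0+yu_1^\beta=0),$$
$$\Delta=\Bigl(\theta_m-\frac1{2\beta}\Bigr)D_++\Bigl(1-\theta_m-\frac1{2\beta}\Bigr)D_- .$$
Then $\deg(K_Y+\Delta)=0$, and the equation of $H$ is a regular function on $X$.

The surface $H$ is the total space of $\mathcal O(-\beta-1)$. We have $D_\pm|_H=E+C_\pm$, where the $C_\pm$ are smooth, transversal to $E$, and disjoint away from $E$. The two coefficients have sum less than 1, so $(H,\Delta|_H)$ is klt. Hence the family is locally stable near $H$.

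The divisor $L=mK_Y+\lfloor m\Delta\rfloor$ has degree $m(\beta-1)-(m-2)\beta=2\beta-m$. So $L|_H+E$ has degree $\beta-m-1\ge0$. Thus $L|_H$ has a section on $H\setminus E$ with a pole along $E$. This is a section of the reflexive sheaf on the special fibre of $X$, and it does not lift to $H^0(X,L)=H^0(Y,L)$. Now let $\beta\to\infty$.

**Example 3: Questions 9 and 10 of [K18a].** If $j\ge\alpha+\beta$, the Čech class $u_0^{j-\alpha-\beta}/(xy)$ is nonzero in $H^1(Y\setminus E,\mathcal O(j))$. So the divisorial sheaf of degree $j$ on $X$ has depth 2 at the vertex.

Question 9 asks whether, for coefficients at least $\frac23$, the sheaf $\omega_X^{[m]}(\lfloor m\Delta\rfloor)$ has depth at least 3 at points of codimension at least 3 that are not lc centers. Take $(N,\alpha,\beta)=(1,6,9)$ and $\Delta=\frac{13}{18}(y^2=x^3)$. This gives a klt threefold, since $\frac{13}{18}<\frac56$. For $m=4$ the sheaf has degree $16\ge15$, so the answer is no.

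Question 10 asks whether $\omega_X^{[m+1]}(\lceil m\Delta\rceil)$ is $S_3$ along a Cartier divisor $H$, when $(X,H+\Delta)$ is lc with coefficients at least $\frac12$. Take $(N,\alpha,\beta)=(5,1,1)$ and $H=(xu_0+yu_1=0)$. Let $\Delta$ be $\frac47$ times the pullback of seven general hyperplanes. For $m=2$ the sheaf has degree 2, so the answer is again no.
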